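\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\title{Hermitian multi-matrix models without convexity and at complex coupling:
an application of convex-concave HJBI equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the topological expansion of the free energy, to all orders and with factorial remainder bounds, for every stable polynomial Hermitian multi-matrix model at small positive coupling. Neither convexity nor a cutoff is assumed. For stable quartic potentials, and for coercive potentials of any degree $D$, we show that the partition function has no zeros in a sector of complex couplings whose radius is independent of the matrix size $N$ and whose half-angle is any number below $\pi/2+D\pi/4$. The topological expansion holds in this sector, and the perturbation series is Borel--Le Roy summable uniformly in $N$. The proof represents the integral through a zero-sum game between the real and imaginary parts of a drift. A comparison principle for stochastic Riccati equations gives dimension-free Hessian estimates for the Hamilton-Jacobi-Bellman-Isaacs (HJBI) equation of this game.

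\vspace{0.3cm}
\noindent\textbf{2020 AMS Mathematics subject classification}: 60B20; 49L12; 81T08; 40G10.

\vspace{0.3cm}
\noindent\textbf{Keywords}: multi-matrix model; topological expansion; Borel summability; Hamilton-Jacobi-Bellman-Isaacs equation; stochastic Riccati equation.
\end{abstract}

\section{Introduction}\label{intro}
Let $G_1,\ldots,G_m$ be independent $N\times N$ GUE matrices and let $W$ be a noncommutative polynomial. It has been known since \cite{tHooft,BIPZ} that the logarithm of
\begin{align}\label{ZN}
 Z_N(\lambda)=\E\exp\big(-\lambda N\Tr W(G_1,\ldots,G_m)\big)
\end{align}
is, as a formal series, a generating function of coloured maps sorted by genus. At fixed $N$ this series is in general divergent. Two questions arise: does the genus expansion describe the integral as $N\to\infty$, and does the series in $\lambda$ determine the integral uniformly in $N$?

For one matrix the first question was answered in \cite{EM}. For several matrices and small real coupling it was answered in \cite{GMS06,GMS07,MS} when the action is convex, and \cite{GMS06} also treats integrals restricted to a ball in operator norm. A different approach to the expansion is developed in \cite{PS}. Some non-convex potentials are covered by the confinement conditions of \cite{GMS22}, which give bounds on the matrices and limiting Dyson--Schwinger equations. All these hypotheses serve to exclude large eigenvalues. They are stronger than the natural requirement that the action be bounded below.

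The second question calls for complex $\lambda$. The integrand then oscillates, cancellations of exponential order $N^2$ occur, and the first task is to show that $Z_N(\lambda)\neq0$. The loop vertex expansion achieves this, together with uniform Borel summability, for quartic one-matrix models \cite{Riv,GK} and for one-matrix monomials of higher degree \cite{KRS}. Riemann--Hilbert methods also apply to one matrix \cite{BGM}. These approaches depend on the special form of the interaction, and we know of no such result for general polynomials in several Hermitian matrices. The analogous question for unitary integrals was raised in \cite{CGM}; see \cite{Novak} for the HCIZ and BGW integrals. That setting is compact and has no large-field problem, and we do not discuss it here.

We answer both questions at small coupling.
\begin{itemize}
\item For $\lambda>0$, the genus expansion holds to all orders as soon as $W$ is stable, that is, $\Tr W$ is bounded below by a quadratic function uniformly in the matrix size. For homogeneous $W$ of degree at least three this says exactly that \eqref{ZN} is finite for all $N$.
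\item For stable quartic $W$, and for coercive $W$ of any degree, $Z_N$ has no zeros in a sector independent of $N$. The genus expansion holds there and the series in $\lambda$ is uniformly summable. In the quartic case the half-angle can be any number below $3\pi/2$, which is optimal.
\end{itemize}
We do not treat large couplings, nor complex couplings for non-coercive potentials of degree above four.

We now describe the method. Write the Gaussian matrices as the endpoint of a Brownian motion and add a complex adapted drift. The integral is unchanged if we insert the complex Girsanov factor. The real part of the drift acts as a control and the imaginary part as an adversary, which leads to the equation
\begin{align}\label{HJB}
 \partial_tU+\frac12\Delta_xU-\frac12|\nabla_xU|^2+\frac12|\nabla_yU|^2=0,\qquad U(1,\cdot)=\Psi .
\end{align}
This equation is degenerate, its Hamiltonian is neither convex nor concave, and its dimension is $2mN^2$. The idea for handling it comes from Liao, Liu, Mou and Sun \cite{LLMS}, who study robust mean field control. They observe that along a characteristic the Hessian of the solution satisfies a symmetric stochastic Riccati equation, and that such equations preserve the order of matrices even when the quadratic term is indefinite. Block diagonal barriers then give dimension-free bounds for convex-concave data. Three further steps are needed here.
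\begin{itemize}
\item We construct an almost convex-concave terminal cost $\Psi$ that equals the real part of the action on small fields and lies below it on large fields. A compression argument reduces the large-field inequality to stability, and a concave penalty confines the adversary. The Hessian of $\Psi$ is not small, so the one-sided nature of the Riccati comparison matters.
\item The Hessian bound makes the optimal trajectory a Lipschitz function of the noise, uniformly in $N$. It therefore has no large eigenvalues with overwhelming probability, and the integrand along it is almost constant, phase included.
\item The resulting approximation of $\log Z_N$ is almost holomorphic in a full disc of couplings. Varying the large-field threshold gives the remainder estimates.
\end{itemize}
The real version of the drift representation is that of \cite{BD}. It was applied to convex matrix models in \cite{Dab}, and the corresponding HJB equation was used in \cite{Jekel}. Bounding operator norms by concentration is familiar from \cite{GMS06,Jekel}. Maximum principles on complex contours go back at least to \cite{SW}.

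Section \ref{main} states the results, Section \ref{examples} gives examples, and Section \ref{proofs} contains the proofs.

\section{The model and main results}\label{main}
\subsection{The matrix model}
Fix $m\geq1$ and $D\geq3$. A polynomial is a sum $V=\sum_wc_ww$ over words of length $1\leq|w|\leq D$ in $m$ noncommuting letters. It is self-adjoint if reversing a word conjugates its coefficient. We write $V_j$ for the homogeneous part of degree $j$.

Let $H$ be the real space of $m$-tuples of Hermitian $N\times N$ matrices, and let $H_\C$ be the space of $m$-tuples of complex matrices. For $z,z'\in H_\C$ put
\begin{align*}
 z\cdot z'=N\sum_i\Tr z_iz_i',\qquad |z|^2=N\sum_i\Tr z_i^*z_i,\qquad \|z\|=\max_i\|z_i\|_{\rm op}.
\end{align*}
Thus $|z|\leq\sqrt m\,N\|z\|$. Gradients are taken with respect to the form $z\cdot z'$. We identify $(x,y)\in H^2$ with $x+iy\in H_\C$, and write $\langle\cdot,\cdot\rangle$ for the Euclidean product of $H^2$. We abbreviate $\Tr x^2=\sum_i\Tr x_i^2$. Let $B$ be a standard Brownian motion in $H$, and let $\E_t$ denote conditional expectation given its past. Then $B_1$ has the law of $(G_1,\ldots,G_m)$.

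\begin{definition}
A self-adjoint polynomial $W$ is \emph{stable} if there is $C$ such that
\[
 \Tr W(x)\geq-C(n+\Tr x^2)
\]
for all $n$ and all tuples $x$ of Hermitian $n\times n$ matrices. It is \emph{coercive} if $D$ is even and there is $\delta>0$ such that $\Tr W_D(x)\geq\delta\sum_i\Tr x_i^D$ for all such $n$ and $x$.
\end{definition}

By H\"older's inequality, coercive polynomials are stable. For stable $W=\sum_wc_ww$, the free energy $F_N=N^{-2}\log Z_N$ is smooth on a right neighbourhood of $0$. By Wick's formula (see \cite{GMS06}), its Taylor coefficients at $0$ are the finite sums
\begin{align}\label{Wick}
 f_k(N)=\sum_{g\geq0}\frac{f_{k,g}}{N^{2g}},\qquad
 f_{k,g}=\frac{(-1)^k}{k!}\sum_{w_1,\ldots,w_k}c_{w_1}\cdots c_{w_k}\,\mathcal M_g(w_1,\ldots,w_k).
\end{align}
Here $\mathcal M_g$ counts the colour-preserving pairings of the half-edges of $k$ labelled stars of types $w_1,\ldots,w_k$ that produce a connected map of genus $g$. Set $\mathcal F_g(\lambda)=\sum_{k\geq1}f_{k,g}\lambda^k$.

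\begin{theorem}\label{real}
Let $W$ be stable. There are $\lambda_0,C>0$ such that every $\mathcal F_g$ converges for $|\lambda|\leq\lambda_0$ and, for all $N,K,G\geq1$ and $0<\lambda<\lambda_0$,
\begin{align}
 \Big|F_N(\lambda)-\sum_{1\leq k<K}f_k(N)\lambda^k\Big|&\leq C^{K+1}\Big(1+\frac KN\Big)^{(D-2)K/2}|\lambda|^K,\label{Gevrey}\\
 \Big|F_N(\lambda)-\sum_{0\leq g<G}N^{-2g}\mathcal F_g(\lambda)\Big|&\leq C\,(2G)!\Big(\frac{2D}N\Big)^{2G}.\label{genus}
\end{align}
\end{theorem}

Taking $2G$ close to $N/(2D)$ makes the error in \eqref{genus} exponentially small in $N$.

\begin{theorem}\label{complex}
Suppose that $W$ is coercive, or that $D=4$ and $W$ is stable. Let $0<\theta<\pi/2+D\pi/4$. There are $\lambda_0,C>0$ such that, for every $N\geq1$, the function $Z_N$ continues holomorphically from the positive axis to the sector
\[
 \{0<|\lambda|<\lambda_0,\ |\arg\lambda|<\theta\}
\]
of the Riemann surface of the logarithm, and has no zeros there. The continuation of $F_N$ satisfies \eqref{Gevrey} and \eqref{genus} throughout the sector.
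\end{theorem}

\begin{corollary}\label{Borel}
Under the hypotheses of Theorem \ref{complex}, put $s=D/2-1$. The series $\mathcal B_N(t)=\sum_kf_k(N)t^k/\Gamma(1+sk)$ converges in a disc independent of $N$ and continues analytically along the positive axis. For $\lambda>0$ below a threshold independent of $N$,
\[
 F_N(\lambda)=\int_0^\infty e^{-t}\mathcal B_N(\lambda t^s)\,dt .
\]
\end{corollary}

\subsection{Well-posedness of the HJBI equation}
In this subsection $H$ may be any Euclidean space. Let $J=\diag(I,-I)$ act on $H^2$.

\begin{assumption}\label{saddle}
The function $\Psi:H^2\to\R$ is smooth and its derivatives of each order at least two are bounded. Moreover,
\[
 \|\nabla^2\Psi\|_{\rm op}\leq\Lambda_0,\qquad\nabla^2_{xx}\Psi\geq-\tfrac12I,\qquad\nabla^2_{yy}\Psi\leq\tfrac12I .
\]
\end{assumption}

The characteristic system of \eqref{HJB} started at the origin is
\begin{align}\label{char}
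 \zeta_t=(X_t,Y_t)=(B_t,0)-J\int_0^tP_s\,ds,\qquad P_t=\E_t\nabla\Psi(\zeta_1).
\end{align}

\begin{theorem}\label{wp}
Under Assumption \ref{saddle} the following hold.
\begin{enumerate}
\item[(i)] Equation \eqref{HJB} has a classical solution on $[0,1]\times H^2$. Its spatial derivatives of each order at least two are bounded, and $\|\nabla^2U\|_{\rm op}\leq\Lambda:=\max\{3,\Lambda_0+4\Lambda_0^2\}$.
\item[(ii)] System \eqref{char} has a unique square integrable solution, and $P_t=\nabla U(t,\zeta_t)$. If $(\zeta',P')$ corresponds to another such function $\Psi'$, then
\begin{align}\label{stability}
 \E|\zeta_1-\zeta_1'|^2\leq\E\int_0^1|P_t-P'_t|^2dt\leq4\sup|\nabla\Psi-\nabla\Psi'|^2 .
\end{align}
\end{enumerate}
\end{theorem}

\subsection{A verification theorem for complex integrals}
We return to matrices. Fix $b\in\R$. For a polynomial $V$ with complex coefficients and $L\geq1$, put
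\begin{align*}
 f(z)=\frac{ib}2\,z\cdot z+N\Tr V(z),\qquad |V|_L=\sum_w|c_w|L^{|w|-2}.
\end{align*}
The parameter $b$ will come from rotating the contour, and it need not be small.

Fix a smooth, odd, compactly supported function $\chi$ with $\chi(s)=s$ on $[-3,3]$ and $|\chi|\leq4$. Fix a smooth even function $\psi$ with $\psi=0$ on $[-1,1]$, $0\leq\psi''\leq1$, and $\psi''(s)=1$ for $|s|\geq2$. Let $\chi_L(s)=L\chi(s/L)$ and $\psi_L(s)=L^2\psi(s/L)$ act on each matrix of a tuple by functional calculus. Put $\Pi(x)=N\sum_i\Tr\psi_L(x_i)$ and $M=8(1+b^2)$. Our terminal cost is
\begin{align}\label{Psi}
 \Psi(x,y)=-b\,x\cdot y+\Re N\Tr V\big(\chi_L(x)+i\chi_L(y)\big)-M\,\Pi\Big(y-\frac bMx\Big)-\frac18\Pi(x).
\end{align}
Given a solution of \eqref{char}, let $p_t\in H_\C$ be the vector identified with $JP_t$. Thus $p_t=(\nabla_xU-i\nabla_yU)(t,\zeta_t)$ is a martingale and $d\zeta_t=dB_t-p_t\,dt$. Define the action and the defect by
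\begin{align}\label{action}
 \mathcal A=f(\zeta_1)-\int_0^1p_t\cdot dB_t+\frac12\int_0^1p_t\cdot p_t\,dt,\qquad \mathfrak d=\nabla f(\zeta_1)-p_1 .
\end{align}

We say that $V$ is \emph{$(L,\varepsilon)$-stable} if, for all $n$ and all tuples $x,y$ of Hermitian $n\times n$ matrices with $\|y\|\leq4L$,
\begin{align}\label{strip}
 \Re\Tr V(x+iy)\geq-\varepsilon(nL^2+\Tr x^2).
\end{align}
When $b=0$ and $V$ is self-adjoint, which we call \emph{the real case}, we require \eqref{strip} only for $y=0$.

\begin{theorem}\label{verification}
There are positive constants $\varepsilon,c,C,L_0$, depending only on $(m,D,b)$, with the following properties. Let $N\geq1$, $L\geq L_0$ and $|V|_L\leq\varepsilon$.
\begin{enumerate}
\item[(i)] The function \eqref{Psi} satisfies Assumption \ref{saddle} with $\Lambda_0\leq C$, and
\[
 |\E\mathcal A|\leq CN^2L^2,\qquad\E|\mathfrak d|^2\leq e^{-cNL^2}.
\]
\item[(ii)] If $V$ is also $(L,\varepsilon)$-stable, then
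\[
 \big|e^{\E\mathcal A}\,\E e^{-f(B_1)}-1\big|\leq e^{-cNL^2}\leq\tfrac12 .
\]
\end{enumerate}
\end{theorem}

\section{Examples}\label{examples}
\paragraph{Homogeneous potentials.} Let $W$ be self-adjoint and homogeneous of degree $D\geq3$. If $\Tr W(x)<0$ for some tuple of size $n$, then $Z_n(\lambda)=+\infty$ for every $\lambda>0$. Otherwise $W$ is stable. So Theorem \ref{real} covers every such model that is defined for all $N$, and Theorem \ref{complex} covers every quartic one.

\paragraph{Commutator and $ABAB$ interactions.} The massive Yang--Mills matrix model has $W=-\sum_{i<j}[x_i,x_j]^2$. This potential is stable, but it is neither convex nor coercive. The potential $x_1^4+x_2^4+2\alpha x_1x_2x_1x_2$, symmetrized to be self-adjoint, is stable for real $|\alpha|\leq1$, because $2|\Tr x_1x_2x_1x_2|\leq\Tr(x_1^4+x_2^4)$. Both models are therefore Borel summable uniformly in $N$.

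\paragraph{The angle.} For $m=N=1$ and $W=x^4$ we have $Z_1(\lambda)=\sqrt{2z/\pi}\,e^zK_{1/4}(z)$ with $z=1/(32\lambda)$. Near $\arg z=3\pi/2$, the connection formula for the Bessel function gives
\[
 Z_1=1+O(z^{-1})+i\sqrt2\,e^{2z}\big(1+O(z^{-1})\big).
\]
Hence zeros accumulate at $\lambda=0$ along $\arg\lambda=-3\pi/2$, and the bound on $\theta$ in Theorem \ref{complex} cannot be increased for $D=4$.

\section{Proofs for main results}\label{proofs}
\subsection{Proofs for Theorem \ref{wp}}
The next lemma is a special case of the comparison principle of \cite{LLMS}; the deterministic version is in \cite{AFIJ}. We include its short proof.

\begin{lemma}\label{comparison}
Let $S$ and $\bar S$ be bounded, continuous, adapted, symmetric matrix processes on $[t,1]$. Suppose that each solves $dS_s=S_sJS_s\,ds+d(\text{martingale})$ and that $S_1\leq\bar S_1$. Then $S_t\leq\bar S_t$.
\end{lemma}
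\begin{proof}
The difference $R=\bar S-S$ has drift $AR+RA^\top$, where $A=\frac12(S+\bar S)J$. Let $\Gamma$ solve $\dot\Gamma=-\Gamma A$ with $\Gamma_t=I$. Then $\Gamma R\Gamma^\top$ is a bounded martingale, so $R_t=\E_t[\Gamma_1R_1\Gamma_1^\top]\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wp}]
\emph{Step 1: local solutions.} Let $\Phi$ be smooth, with bounded derivatives of each order at least two and $\|\nabla^2\Phi\|_{\rm op}\leq\Lambda$. Let $0\leq T-t\leq1/(2\Lambda)$ and $z\in H^2$. The map
\[
 \xi\longmapsto\nabla\Phi\Big(z+(B_T-B_t,0)-J\int_t^T\E_s\xi\,ds\Big)
\]
contracts both the $L^2$ distance and the $L^\infty$ distance by a factor $1/2$. Let $\xi^{t,z}$ be its fixed point in $L^2$. Put $P_s=\E_s\xi^{t,z}$ and $\zeta_s=z+(B_s-B_t,0)-J\int_t^sP_r\,dr$. Apply the implicit function theorem in $L^\infty$ to $\xi^{t,z'}-\xi^{t,z}$. It shows that $\xi^{t,z}$ is smooth in $z$, with derivatives of each positive order bounded uniformly in $(t,z)$. Define
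\[
 U(t,z)=\E\Big[\Phi(\zeta_T)+\frac12\int_t^T\langle P_s,JP_s\rangle ds\Big].
\]
When we differentiate in $z$, the terms containing the derivative of $P$ cancel, since $P_s=\E_s\nabla\Phi(\zeta_T)$. Hence $\nabla U(t,z)=\E\xi^{t,z}$. Uniqueness of the fixed point and independence of the Brownian increments give
\[
 P_s=\nabla U(s,\zeta_s),\qquad U(t,z)=\E\Big[U(s,\zeta_s)+\frac12\int_t^s\langle P_r,JP_r\rangle dr\Big].
\]
Expand $U(s,\cdot)$ at $z$ in the last identity. This first shows that $U$ is locally Lipschitz in time. Its spatial derivatives, being locally bounded to every order, are then jointly continuous. Letting $s\downarrow t$ now gives \eqref{HJB}, with terminal value $\Phi$ at time $T$.

\emph{Step 2: the a priori estimate.} Suppose that a solution with terminal value $\Psi$ and this regularity has been built on $[t,1]$. Start $d\zeta_s=(dB_s,0)-J\nabla U(s,\zeta_s)ds$ from any point at time $t$. Differentiating \eqref{HJB} and applying It\^o's formula, we find that $\nabla U(s,\zeta_s)$ is a martingale and that $S_s=\nabla^2U(s,\zeta_s)$ solves the equation in Lemma \ref{comparison}. Put $a=\Lambda_0+4\Lambda_0^2$. Assumption \ref{saddle} and Young's inequality give
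\[
 -\diag\big(\tfrac34I,aI\big)\leq S_1\leq\diag\big(aI,\tfrac34I\big).
\]
The functions $\alpha_s=a/(1+a(1-s))$ and $\beta_s=3/(4-3(1-s))$ satisfy $\dot\alpha=\alpha^2$ and $\dot\beta=-\beta^2$. So $\diag(\alpha_sI,\beta_sI)$ and $-\diag(\beta_sI,\alpha_sI)$ solve the same Riccati equation on $[0,1]$. Lemma \ref{comparison} yields $\|\nabla^2U(t,\cdot)\|_{\rm op}\leq\max\{a,3\}=\Lambda$. We can therefore repeat Step 1 with $\Phi=U(t,\cdot)$, always with the same step length. This proves (i) and the existence part of (ii).

\emph{Step 3: stability.} This is the monotonicity argument of \cite{PW}. The mixed second derivatives cancel in $\langle J\nabla^2\Psi\,h,h\rangle$, so
\begin{align}\label{monotone}
 \langle J\nabla\Psi(z)-J\nabla\Psi(z'),z-z'\rangle\geq-\tfrac12|z-z'|^2 .
\end{align}
Let $\delta$ denote the difference of two solutions, and put $A^2=\E\int_0^1|\delta P_t|^2dt$. Since $\delta\zeta_1=-J\int_0^1\delta P_t\,dt$, we have $\E|\delta\zeta_1|^2\leq A^2$. Since $\delta P$ is a martingale,
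\[
 A^2=-\E\langle J\delta P_1,\delta\zeta_1\rangle\leq\tfrac12A^2+A\sup|\nabla\Psi-\nabla\Psi'| .
\]
This proves \eqref{stability} and uniqueness.
\end{proof}

\subsection{Proofs for Theorem \ref{verification}}
In this subsection $c$ and $C$ depend only on $(m,D,b)$ and may change from line to line. We assume $|V|_L\leq\varepsilon$. We take $\varepsilon$ small and $L_0$ large in terms of $(m,D,b)$. In particular, powers of $N$ and $L$ can be absorbed into $e^{-cNL^2}$ by decreasing $c$.

\begin{lemma}\label{Psi-properties}
The function \eqref{Psi} satisfies Assumption \ref{saddle} with $\Lambda_0\leq C$. It equals $\Re f$ on $\{\|x\|<L/2,\ \|y\|<L/2\}$. Moreover,
\begin{align}\label{Psi-bounds}
 \|\nabla_y\Psi+My\|\leq3ML,\qquad|\nabla\Psi(0)|\leq C\varepsilon NL .
\end{align}
If $\Psi'$ corresponds to another polynomial $V'$, then $\sup|\nabla\Psi-\nabla\Psi'|\leq CNL|V-V'|_L$.
\end{lemma}
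\begin{proof}
The derivatives of a matrix function are given, in an eigenbasis, by divided differences. Hence $\nabla\Pi(x)=\psi_L'(x)$ and $0\leq\nabla^2\Pi\leq I$. For fixed $N$, the derivatives of $\Psi$ of each order at least two are bounded.

Write $\chi$ as a Fourier integral and apply Duhamel's formula to $e^{i\omega x}$. This shows that the first derivative of $x\mapsto\chi_L(x)$ is bounded by $C$, both for the operator norm and for the Hilbert--Schmidt norm. It also shows that the second derivative in a direction $h$ has trace norm at most $CL^{-1}\Tr h^2$.

On $\{\|z\|\leq8L\}$, the gradient of $N\Tr V$ satisfies $\|\cdot\|\leq C|V|_LL$, and its Hessian is bounded by $C|V|_L$. Let $T$ be the second term of \eqref{Psi}. By the chain rule,
\[
 \|\nabla_xT\|+\|\nabla_yT\|\leq C|V|_LL,\qquad\|\nabla^2T\|_{\rm op}\leq C|V|_L .
\]
Consequently $\nabla^2_{xx}\Psi\geq-(b^2/M+\frac18+C\varepsilon)I\geq-\frac12I$ and $\nabla^2_{yy}\Psi\leq C\varepsilon I\leq\frac12I$. The bounds on $\nabla^2\Psi$, $\nabla\Psi(0)$ and $\nabla\Psi-\nabla\Psi'$ also follow. With $q=y-bx/M$ we have
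\[
 \nabla_y\Psi+My=M\big(q-\psi_L'(q)\big)+\nabla_yT .
\]
Since $|s-\psi_L'(s)|\leq2L$, the first bound in \eqref{Psi-bounds} follows. Finally, both penalties vanish and both cutoffs are inactive when $\|x\|,\|y\|<L/2$.
\end{proof}

The next lemma reduces the large-field problem to stability in a smaller dimension.

\begin{lemma}\label{large-field}
If $V$ is $(L,\varepsilon)$-stable, then $\Re f(x+iy)\geq\Psi(x,y)$ for all $x$ and all $\|y\|\leq3L$. In the real case this holds for $y=0$.
\end{lemma}
\begin{proof}
Put $z=x+iy$, $\tilde z=\chi_L(x)+iy$ and $r=x-\chi_L(x)$. Let $s_1,\ldots,s_k$ be the eigenvalues of $x_1,\ldots,x_m$ of modulus greater than $3L$. We may assume $k\geq1$, since otherwise $z=\tilde z$. Let $\mathcal K_0\subset\C^N$ be the sum of the ranges of the $r_i$. Let $\mathcal K$ be the span of the spaces $w(\tilde z)\mathcal K_0$ over all words $w$ of length at most $D$, including the empty word. Then $n:=\dim\mathcal K\leq Ck$. A subscript $\mathcal K$ will denote compression to $\mathcal K$.

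Expand a word in $z=\tilde z+r$. Each term containing a factor $r_i$ has the same trace as a product of blocks $w(\tilde z)r_j$. On $\mathcal K_0$ we have $w(\tilde z)=w(\tilde z_{\mathcal K})$, and the Hermitian matrices $r_j$ are supported on $\mathcal K_0$. Therefore
\begin{align}\label{compression}
 \Tr V(z)-\Tr V(\tilde z)=\Tr V(z_{\mathcal K})-\Tr V(\tilde z_{\mathcal K}).
\end{align}
We have $|\Tr V(\tilde z_{\mathcal K})|\leq C\varepsilon nL^2$ and $\Tr x_{\mathcal K}^2\leq2\Tr r^2+CnL^2$. Also $nL^2+\Tr r^2\leq C\sum_js_j^2$. By \eqref{strip} in dimension $n$, the real part of \eqref{compression} is at least $-C\varepsilon\sum_js_j^2$.

Since $\psi_L(s)\geq s^2/18$ for $|s|\geq3L$, we obtain
\[
 \Re N\Tr V(z)\geq\Re N\Tr V(\tilde z)-C\varepsilon\Pi(x).
\]
The claim follows once $C\varepsilon\leq1/8$, because $\chi_L(y)=y$ and $\Pi\geq0$.
\end{proof}

\begin{lemma}\label{confinement}
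Almost surely, $\|Y_t\|\leq3L$ and $\|\dot Y_t\|\leq6ML$ for all $t$. In the real case $Y=0$.
\end{lemma}
\begin{proof}
The velocity $\dot Y_t=\nabla_yU(t,\zeta_t)$ is a martingale. Put $\tau_t=M^{-1}+1-t$. Then $Y_t+\tau_t\dot Y_t$ is a martingale too. By \eqref{Psi-bounds} its terminal value has norm at most $3L$, so the same holds at all times. Since $(Y/\tau)^{\textstyle\cdot}=(Y+\tau\dot Y)/\tau^2$, we get
\[
 \|Y_t\|\leq3L\tau_t\int_0^t\tau_s^{-2}ds\leq3L .
\]
It follows that $\|\dot Y_t\|\leq6L/\tau_t\leq6ML$. In the real case $\Psi$ is even in $y$, and uniqueness for \eqref{char} gives $Y=-Y$.
\end{proof}

\begin{lemma}\label{concentration}
For every $s\geq L/2$ we have $\mathbb P\big(\max\{\|X_1\|,\|Y_1\|\}\geq s\big)\leq e^{-cNs^2}$.
\end{lemma}
\begin{proof}
By Theorem \ref{wp} and Lemma \ref{Psi-properties}, the drift of $\zeta$ is $\Lambda$-Lipschitz with $\Lambda\leq C$. By Gronwall's inequality, $\zeta_1$ is an $\ell$-Lipschitz function of $B$ along Cameron--Martin directions, where $\ell=e^\Lambda$.

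Let $\bar z=\E\zeta_1$. The Gaussian Poincar\'e inequality, applied to each coordinate, gives $\E|\zeta_1-\bar z|^2\leq2mN^2\ell^2$. By \eqref{char}, $\bar z=-J\E\nabla\Psi(\zeta_1)$, and hence $|\bar z+J\nabla\Psi(\bar z)|\leq CN$. Now \eqref{monotone} and \eqref{Psi-bounds} give $|\bar z|\leq CN(1+\varepsilon L)$. The function $\Psi$ is invariant under simultaneous unitary conjugation, and by uniqueness so is the law of $\zeta_1$. So the components of $\bar z$ are scalar matrices, and $\|\bar z\|\leq|\bar z|/N\leq L/4$.

Let $A$ be one of the $2m$ Hermitian components of $\zeta_1-\bar z$. For a unit vector $v\in\C^N$, the variable $v^*Av$ is centred and $\ell N^{-1/2}$-Lipschitz. Gaussian concentration gives $\mathbb P(|v^*Av|\geq u)\leq2e^{-Nu^2/(2\ell^2)}$. The unit sphere has a $\frac14$-net with at most $81^N$ points, and $\|A\|_{\rm op}\leq2\max|v^*Av|$ over this net. The probability in the statement is thus at most $4m\,81^Ne^{-Ns^2/(32\ell^2)}$, which suffices for large $L_0$.
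\end{proof}

\begin{lemma}\label{Girsanov}
If $V$ is $(L,\varepsilon)$-stable, then $\E e^{-f(B_1)}=\E e^{-\mathcal A}$.
\end{lemma}
\begin{proof}
In this proof constants may depend on $N$ and $L$. For $\|y\|<4L$ and $\varepsilon<1/8$, \eqref{strip} gives $|e^{-f(x+iy)}|\leq Ce^{|x|^2/8}$. Hence $v(t,z)=\E e^{-f(z+B_1-B_t)}$ is holomorphic in this strip and continuous up to $t=1$. It solves $\partial_tv+\frac12\Delta_xv=0$ and satisfies $|v(t,x+iy)|\leq Ce^{|x|^2/6}$. In the real case we use $v$ only at $y=0$.

By Lemma \ref{confinement}, $\zeta$ stays in the domain of $v$. It\^o's formula and the Cauchy--Riemann equations show that
\[
 \mathcal N_t=v(t,\zeta_t)\exp\Big(\int_0^tp_s\cdot dB_s-\frac12\int_0^tp_s\cdot p_s\,ds\Big)
\]
is a local martingale. It runs from $\mathcal N_0=\E e^{-f(B_1)}$ to $\mathcal N_1=e^{-\mathcal A}$.

Let $\mathcal E$ be the stochastic exponential of $\int\Re p_s\cdot dB_s$. Since $|p_t|\leq C(1+\sup_{s\leq t}|B_s|)$, Bene\v s's criterion \cite[Corollary 3.5.16]{KS} shows that $\mathcal E$ is a martingale. Under $\mathbb Q=\mathcal E_1\mathbb P$, the process $X$ is a Brownian motion and $\mathcal N/\mathcal E$ is a local martingale. By Lemma \ref{confinement},
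\[
 |\mathcal N_t/\mathcal E_t|=|v(t,\zeta_t)|\exp\Big(\frac12\int_0^t|\dot Y_s|^2ds\Big)\leq C\sup_{s\leq1}e^{|X_s|^2/6}.
\]
The right side is $\mathbb Q$-integrable by Doob's inequality. So $\mathcal N/\mathcal E$ is a $\mathbb Q$-martingale, and $\E\mathcal N_1=\mathcal N_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{verification}]
Put $\Theta=(1+\|\zeta_1\|/L)^D$ and $\Delta=\Re f(\zeta_1)-\Psi(\zeta_1)$. We have
\[
 |f(\zeta_1)|+|\Psi(\zeta_1)|\leq CN^2L^2\Theta,\qquad|\nabla f(\zeta_1)|+|p_1|\leq CNL\Theta .
\]
By Lemma \ref{concentration}, each moment of $\Theta$ is bounded uniformly in $N$ and $L$. As $p$ is a martingale, this gives $|\E\mathcal A|\leq CN^2L^2$. On the event $\{\|X_1\|,\|Y_1\|<L/2\}$, the function $\Psi$ equals $\Re f$ near $\zeta_1$. On this event $\Delta=0$, and $\mathfrak d=0$ by the Cauchy--Riemann equations. Lemma \ref{concentration} and the Cauchy--Schwarz inequality therefore give
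\begin{align}\label{small-defect}
 \E|\mathfrak d|^2+\E|\Delta|\leq e^{-cNL^2}.
\end{align}
Together with Lemma \ref{Psi-properties}, this proves (i).

For (ii), we first bound the variance of $\mathcal A$. Fix $t$ and $h\in H$, and let $\mathsf D$ be the Malliavin derivative at time $t$ in the direction $h$. The drift of $\zeta$ is smooth and $\Lambda$-Lipschitz. Hence $|\mathsf D\zeta_s|\leq\ell|h|$, the process $\mathsf Dp_s$ is bounded and adapted, and $\mathcal A$ is Malliavin differentiable in $L^2$. We have $\mathsf D\zeta_1=h-\int_t^1\mathsf Dp_s\,ds$ and
\[
 \mathsf D\mathcal A=\nabla f(\zeta_1)\cdot\mathsf D\zeta_1-p_t\cdot h-\int_t^1\mathsf Dp_s\cdot dB_s+\int_t^1p_s\cdot\mathsf Dp_s\,ds .
\]
Since $p_s=\E_sp_1$, the last integral has conditional expectation $\E_t[p_1\cdot(h-\mathsf D\zeta_1)]$. Thus
\[
 \E_t\mathsf D\mathcal A=\E_t[\mathfrak d\cdot\mathsf D\zeta_1].
\]
We apply the Clark--Ocone formula to the real and imaginary parts and obtain
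\begin{align}\label{variance}
 \E|\mathcal A-\E\mathcal A|^2\leq2\ell^2\,\E|\mathfrak d|^2 .
\end{align}

Next, It\^o's formula and \eqref{HJB} give
\[
 \Psi(\zeta_1)-U(0,0)=\Re\Big(\int_0^1p_t\cdot dB_t-\frac12\int_0^1p_t\cdot p_t\,dt\Big),
\]
so that $\Re\mathcal A=U(0,0)+\Delta$. Lemmas \ref{large-field} and \ref{confinement} show that $\Delta\geq0$. Hence $\Re(\mathcal A-\E\mathcal A)\geq-\E\Delta\geq-1$. For $\Re u\geq-1$ we have $|e^{-u}-1|\leq e|u|$. Lemma \ref{Girsanov} now gives
\[
 \big|e^{\E\mathcal A}\,\E e^{-f(B_1)}-1\big|\leq e\,\E|\mathcal A-\E\mathcal A| ,
\]
and (ii) follows from \eqref{small-defect} and \eqref{variance}.
\end{proof}

\subsection{Proofs for Theorems \ref{real} and \ref{complex} and Corollary \ref{Borel}}
Constants may now also depend on $W$ and $\theta$, but never on $N$, $L$, $K$ or $G$. We first check \eqref{strip} for complex couplings.

\begin{lemma}\label{sectorial}
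Let $W$ be as in Theorem \ref{complex}. Then $\Tr W_D\geq0$ on Hermitian tuples. For all $\eta,\sigma_0>0$ there is $C$ such that
\[
 \big|\Tr W(\sigma(x+iy))-\sigma^D\Tr W_D(x)\big|\leq\eta\Tr W_D(x)+CL^{D-2}(nL^2+\Tr x^2)
\]
for all complex $|\sigma|\leq\sigma_0$, all $L\geq1$, and all Hermitian tuples $x,y$ of any size $n$ with $\|y\|\leq4L$.
\end{lemma}
\begin{proof}
Let $W$ be coercive. By H\"older's inequality, a term of degree $j<D$ in $x$ is bounded by
\[
 CL^{D-j}n^{1-j/D}\Big(\sum_i\Tr x_i^D\Big)^{j/D}.
\]
Young's inequality completes this case.

Let $D=4$ and let $W$ be stable. Put $Q=L^2(nL^2+\Tr x^2)$. The terms of degree at most two in $x$ are bounded by $CQ$. Stability, applied to $\pm tx$ with $t>0$, gives
\[
 t^3|\Tr W_3(x)|\leq t^4\Tr W_4(x)+C(n+t^2\Tr x^2).
\]
Letting $t\to\infty$ shows that $\Tr W_4\geq0$. Taking $t$ small controls the term $\sigma^3\Tr W_3(x)$. The only remaining term is $i\sigma^4T$, where $T=\frac d{dt}\Tr W_4(x+ty)|_{t=0}$. We have
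\[
 0\leq\Tr W_4(x\pm ty)\leq\Tr W_4(x)\pm tT+C_tQ .
\]
Hence $|T|\leq t^{-1}(\Tr W_4(x)+C_tQ)$, and we take $t$ large.
\end{proof}

\paragraph{Rotation of the contour.} Under the hypotheses of Theorem \ref{complex}, consider
\begin{align*}
 I(\sigma,\lambda)=\sigma^{mN^2}\,\E\exp\Big(-\frac{\sigma^2-1}2B_1\cdot B_1-\lambda N\Tr W(\sigma B_1)\Big).
\end{align*}
Let $\sigma$ range over a compact subset of $\{|\arg\sigma|<\pi/4\}$, and let $|\arg\lambda+D\arg\sigma|$ stay below a fixed number less than $\pi/2$. By Lemma \ref{sectorial} with $y=0$, the integral is dominated, and hence holomorphic, when $|\lambda|$ is below a threshold independent of $N$. A real rescaling of the integration variable shows that $I$ is unchanged when $\sigma$ is multiplied by a positive number close to $1$. So $\partial_\sigma I=0$. We also have $I(1,\lambda)=Z_N(\lambda)$ for $\lambda>0$, and $I(\sigma,0)=1$.

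For $|\varphi|<\pi/4$ and $0<\eta<\pi/2$, set
\[
 \sigma=\frac{e^{-i\varphi}}{\sqrt{\cos2\varphi}},\qquad b=-\tan2\varphi,\qquad\Sigma=\{|\arg\lambda-D\varphi|\leq\pi/2-\eta\}.
\]
Then $\sigma^2=1+ib$. Finitely many such sectors, consecutive ones overlapping, cover $\{|\arg\lambda|\leq\theta\}$. The corresponding functions $I(\sigma,\cdot)$ agree on the overlaps, because $\partial_\sigma I=0$ at all intermediate angles. They define the continuation of $Z_N$. On $\Sigma$ it is given by
\begin{align}\label{rotated}
 Z_N(\lambda)=\sigma^{mN^2}\,\E e^{-f_\lambda(B_1)},
\end{align}
where $f_\lambda$ is the function $f$ associated with $b$ and $V_\lambda(z)=\lambda W(\sigma z)$. For Theorem \ref{real} we take instead $\sigma=1$, $b=0$ and $\Sigma=(0,\infty)$, so that we are in the real case.

Fix one such $\Sigma$ and put $\rho_L=c_0L^{2-D}$. If $c_0$ is small enough, then $|V_\lambda|_L\leq\varepsilon$ for all complex $|\lambda|\leq\rho_L$. Moreover, $V_\lambda$ is $(L,\varepsilon)$-stable if in addition $\lambda\in\Sigma\cup\{0\}$. This follows from Lemma \ref{sectorial}, or from the stability of $W$ in the real case.

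\begin{lemma}\label{holomorphic}
Let $L\geq L_0$. The function $Z_N$ has no zeros in $\Sigma\cap\{|\lambda|<\rho_L\}$. Let $F_N$ be the continuous branch of $N^{-2}\log Z_N$ on this set that tends to $0$ at the origin. There is a holomorphic function $h_L$ on the whole disc $\{|\lambda|<\rho_L\}$ such that
\[
 |h_L|\leq CL^2\ \text{ on the disc},\qquad|F_N-h_L|\leq Ce^{-cNL^2}\ \text{ on }\Sigma\cap\{|\lambda|<\rho_L\}.
\]
\end{lemma}
\begin{proof}
The absence of zeros follows from \eqref{rotated} and Theorem \ref{verification}(ii). Part (i) of that theorem does not require stability. It applies on the whole closed disc to
\[
 \mathfrak F(\lambda)=\E\mathcal A=\E\Big[f_\lambda(\zeta_1)+\frac12\int_0^1p_t\cdot p_t\,dt\Big],
\]
where $(\zeta,p)$ depends on $\lambda$.

Let $\delta$ denote increments under a change $\delta\lambda$. By \eqref{stability} and Lemma \ref{Psi-properties}, the $L^2$ norms of $\delta\zeta_1$ and $\delta p$ are at most $CNL^{D-1}|\delta\lambda|$. By Lemma \ref{concentration} and interpolation, $\delta\zeta_1\to0$ in every $L^q$ as $\delta\lambda\to0$. The martingale property gives $\E\int_0^1p_t\cdot\delta p_t\,dt=-\E[p_1\cdot\delta\zeta_1]$. Taylor's formula for the polynomial $f_\lambda$ then yields
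\[
 \delta\mathfrak F=\delta\lambda\;\E\big[N\Tr W(\sigma\zeta_1)\big]+\E[\mathfrak d\cdot\delta\zeta_1]+o(|\delta\lambda|).
\]
So $\mathfrak F$ is Lipschitz. The first term on the right is complex linear in $\delta\lambda$. Hence, almost everywhere,
\[
 |\partial_{\bar\lambda}\mathfrak F|\leq CNL^{D-1}(\E|\mathfrak d|^2)^{1/2}\leq Ce^{-cNL^2}.
\]
By the Cauchy--Pompeiu formula, $\mathfrak F$ is within $Ce^{-cNL^2}$ of a holomorphic function $\tilde{\mathfrak F}$ on the open disc.

On $\Sigma\cap\{|\lambda|<\rho_L\}$, Theorem \ref{verification}(ii) and continuity give
\[
 N^2F_N=mN^2\log\sigma-\mathfrak F+2\pi ij+O(e^{-cNL^2})
\]
for a fixed integer $j$. Letting $\lambda\to0$ shows that $|j|\leq CN^2L^2$. We take $h_L=m\log\sigma+N^{-2}(2\pi ij-\tilde{\mathfrak F})$.
\end{proof}

We also need a rough count of maps. It uses the standard tree--cotree decomposition.

\begin{lemma}\label{maps}
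For all $k\geq1$ and $g\geq0$ we have $|f_{k,g}|\leq C^k(Dk)^{2g}$.
\end{lemma}
\begin{proof}
Consider a connected map of genus $g$ with $e$ edges. Choose a spanning tree, and then a spanning tree of the dual graph that uses none of its edges. Exactly $2g$ edges are left over. Deleting the edges of the dual tree leaves a map with one face.

This one-face map is determined by two pieces of data. The first is a word of length at most $2e$ in three letters. It is read while going round the spanning tree, and records first traversals, second traversals and leftover half-edges. The second is a pairing of the $4g$ leftover half-edges, for which there are at most $(4g)^{2g}\leq(2e)^{2g}$ choices. The deleted edges are noncrossing chords of the single face, so another word of length $2e$ in three letters determines them. After choosing a root, we conclude that there are at most $C^e(2e)^{2g}$ rooted maps of genus $g$ with $e$ edges.

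A pairing counted in \eqref{Wick} is determined by a rooted map with $e\leq Dk/2$ edges, a labelling of its $k$ vertices, and a first half-edge and a word at each vertex. For a given map these further choices have total absolute weight at most $k!\,(D\sum_w|c_w|)^k$. The bound follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{real} and \ref{complex}]
It suffices to work in one of the finitely many sets $\Sigma$. Lemma \ref{holomorphic} excludes zeros there, and the branches of $F_N$ agree on overlaps because they tend to $0$ at the origin.

\emph{Step 1: the expansion in $\lambda$.} Put $L_j=2^jL_0$, $\gamma_j=h_{L_{j+1}}-h_{L_j}$ and $r_j=\rho_{L_{j+1}}/2$. On the disc of radius $2r_j$ we have $|\gamma_j|\leq CL_j^2$. On a radius of this disc contained in $\Sigma$ we have $|\gamma_j|\leq Ce^{-cNL_j^2}$. We use the two-constants theorem in the following form. There is an absolute constant $\omega\in(0,1)$ such that a holomorphic function bounded by $A$ on a disc, and by $a\leq A$ on one of its radii, is bounded by $a^\omega A^{1-\omega}$ on the concentric disc of half the size. After changing $c$ and $C$, it gives
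\[
 |\gamma_j(\lambda)|\leq A_j:=Ce^{-cNL_j^2}\qquad\text{for }|\lambda|\leq r_j .
\]
Let $T_K\gamma_j$ be the Taylor polynomial of $\gamma_j$ of degree $K-1$. Cauchy's estimates give
\begin{align}\label{Cauchy}
 \begin{aligned}
 |\gamma_j(\lambda)-T_K\gamma_j(\lambda)|&\leq2A_j(2|\lambda|/r_j)^K&&\text{if }|\lambda|\leq r_j/2,\\
 |T_K\gamma_j(\lambda)|&\leq2A_j(2|\lambda|/r_j)^K&&\text{if }|\lambda|>r_j/2 .
 \end{aligned}
\end{align}
They also show that the polynomial $\mathcal T_K=T_Kh_{L_0}+\sum_{j\geq0}T_K\gamma_j$ is well defined.

Let $\lambda\in\Sigma$ with $0<|\lambda|\leq r_0/2$, and let $j_*$ be the first index with $|\lambda|>r_{j_*}/2$. By Lemma \ref{holomorphic},
\[
 F_N(\lambda)=h_{L_0}(\lambda)+\sum_{j<j_*}\gamma_j(\lambda)+O(A_{j_*}),
\]
and $A_{j_*}\leq A_{j_*}(2|\lambda|/r_{j_*})^K$. Use the first line of \eqref{Cauchy} for $j<j_*$ and the second for $j\geq j_*$. This gives
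\[
 |F_N(\lambda)-\mathcal T_K(\lambda)|\leq C^{K+1}|\lambda|^K\Big(1+\sum_{j\geq0}L_j^{(D-2)K}e^{-cNL_j^2}\Big).
\]
We have $L^{(D-2)K}e^{-cNL^2/2}\leq(CK/N)^{(D-2)K/2}$ and $\sum_je^{-cNL_j^2/2}\leq C$. So the right side has the form required in \eqref{Gevrey}.

It remains to identify $\mathcal T_K$. An asymptotic expansion at $0$ is unique. The sectors overlap in a chain, and one of them contains the positive axis, where the coefficients are $f_k(N)$. Hence $\mathcal T_K=\sum_{1\leq k<K}f_k(N)\lambda^k$ in every sector, and \eqref{Gevrey} follows.

\emph{Step 2: the expansion in $N$.} Lemma \ref{maps} gives a common disc of convergence for the $\mathcal F_g$. Take $K=\lceil N/(2D)\rceil\leq N$. If $\lambda_0$ is small, the right side of \eqref{Gevrey} is at most
\[
 Ce^{-K}\leq C(2G)!\,K^{-2G}\leq C(2G)!\,(2D/N)^{2G}.
\]
For $k<K$ we have $Dk/N<1/2$, so Lemma \ref{maps} gives
\[
 \Big|f_k(N)-\sum_{g<G}N^{-2g}f_{k,g}\Big|\leq2C^k(2Dk/N)^{2G}.
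\]
For $k\geq K$ we have $2Dk/N\geq1$, and the same quantity bounds $\sum_{g<G}N^{-2g}|f_{k,g}|$. Decrease $\lambda_0$ so that $C\lambda_0\leq e^{-2}$. Multiply these bounds by $|\lambda|^k$, use $k^{2G}\leq(2G)!\,e^k$, and sum over $k$. This proves \eqref{genus}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Borel}]
By \eqref{Gevrey} and Stirling's formula, the remainder of order $K$ is at most $C^{K+1}\Gamma(1+sK)|\lambda|^K$, uniformly in $N$. Theorem \ref{complex} allows us to choose $\theta>s\pi/2$. Watson's theorem (see \cite{Balser}) states that a holomorphic function with such remainder bounds, in a sector of opening greater than $s\pi$, is the Borel--Le Roy sum of its asymptotic series. The disc of convergence of the transform and the range of the integral formula depend only on $C$ and on the sector. They are therefore independent of $N$.
\end{proof}

\end{document}
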